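# A positive Mariño–Vafa formula for toric Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhou proved that the open Gromov–Witten partition function of the resolved conifold with a framed outer brane is the generating series of quantum dimensions. We prove that every BPS coefficient of this series is, up to an explicit sign, the character of a finite-dimensional representation of $SL_2$. This holds for all framings, degrees and Young diagrams. It also holds for every smooth toric Calabi–Yau threefold defined by a convex polygon, with any outer brane. Hence the Gopakumar–Vafa and LMOV invariants of these geometries have prescribed signs and no gaps in the genus. The same argument proves the positivity conjectured by Hausel, Letellier and Rodriguez-Villegas for their two-variable polynomials.

## 1. Results

Put $z=q^{1/2}-q^{-1/2}$. For a partition $\mu$, let $\mu^{\mathsf T}$ be its transpose and let $\kappa_\mu=2\sum_{(i,j)\in\mu}(j-i)$. We use plethystic notation: $p_k[A]$ is obtained by raising every variable in $A$ to the $k$-th power. We set $\operatorname{Exp}[A]=\exp\sum_k p_k[A]/k$, with inverse $\operatorname{Log}$.

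### 1.1. The setting and earlier results

Let $X$ be the toric Calabi–Yau threefold defined by a unimodular triangulation of a convex lattice polygon. An interior edge $e$ gives a rational curve $C_e$ with normal bundle $\mathcal O(f_e-1)\oplus\mathcal O(-f_e-1)$. A boundary edge $e_0$ and an integer $f$ specify a framed outer brane. The partition function is

$$
Z=\sum_{\mu,(\nu_e)}(-1)^{f|\mu|}q^{f\kappa_\mu/2}s_\mu(\mathbf x)\prod_e(-1)^{(f_e+1)|\nu_e|}q^{f_e\kappa_{\nu_e}/2}Q_e^{|\nu_e|}\prod_\tau C_\tau(q). \tag{1}
$$

Here $C_\tau$ is the topological vertex [AKMV] of the partitions on the three sides of the triangle $\tau$. The two triangles adjacent to $e$ see $\nu_e$ and $\nu_e^{\mathsf T}$, with the orientation conventions of [KM, §3.2]. The edge $e_0$ carries $\mu$, and the other boundary edges carry $\emptyset$. By [LLLZ, MOOP], $Z$ is the generating function of open and closed Gromov–Witten invariants, up to the standard normalizations; see [Yu, §2].

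For the resolved conifold, Zhou's theorem [Zh], conjectured in [MV], reads

$$
\frac{Z}{Z|_{\mathbf x=0}}=\sum_\mu(-1)^{f|\mu|}q^{f\kappa_\mu/2}Q^{|\mu|/2}\dim_qR_\mu\;s_\mu(\mathbf x), \tag{2}
$$

where $Q^{|\mu|/2}\dim_qR_\mu=s_\mu[(1-Q)/z]$. There is a transposed formula for the other type of leg.

The BPS content of $Z$ is given by the LMOV invariants [LMV, MV], defined by

$$
\operatorname{Log}Z=\sum_{g,\mathbf d,\lambda}N_{g,\mathbf d,\lambda}\,z^{2g-2}\,Q^{\mathbf d}\,s_\lambda[z\mathbf x].
$$

The numbers $(-1)^{g-1}N_{g,\mathbf d,\emptyset}$ are the Gopakumar–Vafa invariants. The strongest earlier results that I know are the following.

* **The identity.** Ekholm and Shende [ES] extended the identification of curve counts with colored HOMFLYPT invariants to all links, using skein-valued counts.
* **Integrality.** Peng [Pe] and Konishi [Ko] proved it for closed toric invariants, and Luo and Zhu [LZ] for parts of (2). Yu [Yu] proved it for all toric Calabi–Yau threefolds with outer branes, in the basis of winding profiles. Liu, Peng and Zhu [LPZ] proved it for all framed links. These theorems do not determine signs.
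* **Positivity.** Efimov's theorem [Ef] on symmetric quivers applies to the unknot and to strip geometries when $\mathbf x$ is a single variable [KRSS, PS]. That specialization sees only an alternating sum over hook shapes $\lambda$, and strip geometries have no compact divisors. More general positivity is predicted by M-theory and observed in computations [GV, KN, BIJ].

### 1.2. The main theorem

For a representation $V$ of $SL_2$, let $\operatorname{ch}V$ be the trace of $\operatorname{diag}(q,q^{-1})$. The irreducible characters are $\chi_k=q^k+q^{k-2}+\dots+q^{-k}$. Put

$$
\epsilon(\mathbf d,\lambda)=(-1)^{f|\lambda|+\sum_e(f_e+1)d_e}.
$$

**Theorem A.** *For all $X$, $e_0$ and $f\in\mathbb Z$, there are finite-dimensional representations $V_{\mathbf d,\lambda}$ of $SL_2$ such that*

$$
Z=\operatorname{Exp}\Big[\frac1{z^2}\sum_{(\mathbf d,\lambda)\ne(0,\emptyset)}\epsilon(\mathbf d,\lambda)\,\operatorname{ch}V_{\mathbf d,\lambda}\;Q^{\mathbf d}\,s_\lambda[z\mathbf x]\Big].
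$$

*In particular, both sides of Zhou's formula (2) equal*

$$
\operatorname{Exp}\Big[\frac1{z^2}\sum_{d\ge0,\ \lambda\neq\emptyset}(-1)^{f|\lambda|+d}\operatorname{ch}V_{d,\lambda}\;Q^d\,s_\lambda[z\mathbf x]\Big].
$$

The $V_{\mathbf d,\lambda}$ are actual representations, not virtual ones. To my knowledge this is new even for the conifold.

**Corollary 1.** *We have $\epsilon(\mathbf d,\lambda)N_{g,\mathbf d,\lambda}\in\mathbb Z_{\ge0}$ for all $g$, and $|N_{0,\mathbf d,\lambda}|=\dim V_{\mathbf d,\lambda}$. If $G$ is the largest genus with $N_{G,\mathbf d,\lambda}\ne0$, then*

$$
|N_{g,\mathbf d,\lambda}|\ \ge\ \binom{G+g+1}{2g+1}\,|N_{G,\mathbf d,\lambda}|\qquad(0\le g\le G).
$$

*In particular, vanishing in genus zero forces vanishing in every genus. The sign $\epsilon$ depends on $\mathbf d$ only through $\sum d_e[C_e]\in H_2(X,\mathbb Z)$. So for quasi-projective $X$ the same statements hold for the invariants of a homology class.*

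For example, for the conifold with $f\geq0$, direct expansion gives

$$
\operatorname{ch}V_{0,(2)}=\chi_{f-1}+\chi_{f-3}+\cdots,\qquad \operatorname{ch}V_{0,(1,1)}=\chi_{f-2}+\chi_{f-4}+\cdots.
$$

For local $\mathbb P^2$ in degree 3, the Gopakumar–Vafa invariants $27,-10$ give $27+10z^2=7\chi_0+10\chi_1$.

Theorem A concerns one brane. I do not claim it for the arbitrary configurations of several branes allowed in [Yu].

### 1.3. A two-parameter theorem

Write $a,l$ for the arm and leg of a box, and let $*$ invert $q$ and $t$. Put

$$
B_\mu=\sum_{(i,j)\in\mu}q^{j-1}t^{i-1},\qquad T_\mu=\prod_{\square\in\mu}q^at^l,\qquad D_\mu=\prod_{\square\in\mu}(1-q^{a+1}t^{-l})(1-q^{-a}t^{l+1}),
$$

$$
E_{\mu,\nu}=B_\nu+(qt)^{-1}B_\mu^*-(1-q^{-1})(1-t^{-1})B_\mu^*B_\nu .
$$

Let $\tilde H_\mu[Y;q,t]$ be the modified Macdonald polynomial. Fix the following data:

* a finite quiver with vertex set $\mathsf C$ and arrows $\alpha:\alpha^-\to\alpha^+$, with loops allowed;
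* an integer $k_c$ for each vertex and a sign $\sigma_\alpha=\pm1$ for each arrow;
* alphabets $Y_1,\dots,Y_s$ attached to vertices $c_1,\dots,c_s$, not necessarily distinct.

Summing over one partition $\mu_c$ for each vertex, define

$$
\Omega=\sum_{(\mu_c)}\ \prod_c\frac{((-1)^{k_c}v_c)^{|\mu_c|}\,T_{\mu_c}^{k_c}}{D_{\mu_c}}\ \prod_i\tilde H_{\mu_{c_i}}[Y_i;q,t]\ \prod_\alpha\operatorname{Exp}\big[\sigma_\alpha u_\alpha E_{\mu_{\alpha^-},\mu_{\alpha^+}}\big]. \tag{3}
$$

**Theorem B.** *The coefficient of $v^{\mathbf n}u^{\mathbf m}\prod_is_{\lambda^i}[Y_i]$ in $-(1-q)(1-t)\operatorname{Log}\Omega$ equals*

$$
\prod_c(-1)^{(k_c+1)n_c}\prod_\alpha\sigma_\alpha^{m_\alpha}
$$

*times the character, at $\operatorname{diag}(q,t)$, of a finite-dimensional rational representation of $GL_2$.*

Theorem A will follow from the case $t=q^{-1}$. For a second application, let $g\ge0$ and let $\boldsymbol\lambda=(\lambda^1,\dots,\lambda^s)$ be partitions of $n\geq 1$. Hausel, Letellier and Rodriguez-Villegas define

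$$
\mathbb H_{\boldsymbol\lambda}(\mathsf z,\mathsf w)=(\mathsf z^2-1)(1-\mathsf w^2)\Big\langle\operatorname{Log}\sum_\mu\mathcal H_\mu\prod_i\tilde H_\mu[Y_i;\mathsf z^2,\mathsf w^2],\ \prod_ih_{\lambda^i}[Y_i]\Big\rangle,
$$

$$
\mathcal H_\mu=\prod_{\square\in\mu}\frac{(\mathsf z^{2a+1}-\mathsf w^{2l+1})^{2g}}{(\mathsf z^{2a+2}-\mathsf w^{2l})(\mathsf z^{2a}-\mathsf w^{2l+2})}.
$$

They conjectured that $\mathbb H_{\boldsymbol\lambda}(-\mathsf z,\mathsf w)$ is a polynomial with non-negative integer coefficients [HLRV, Conjecture 1.2.1]. Mellit proved that it is a polynomial with integer coefficients [M1], and identified a one-variable specialization with a Poincaré polynomial [M2]. I know of no earlier proof of positivity in two variables.

**Corollary 2.** *For all $g$ and $\boldsymbol\lambda$, the coefficients of $\mathbb H_{\boldsymbol\lambda}(-\mathsf z,\mathsf w)$ are non-negative.*

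We do not prove the further conjecture that $\mathbb H_{\boldsymbol\lambda}$ computes a mixed Hodge polynomial.

### 1.4. Method

Okounkov [Ok, §5.3] showed that the generating series of a factorizable system of sheaves is the plethystic exponential of a virtual class. We determine the sign of that class.

The Hilbert–Chow morphism is semismall, so it sends vector bundles to perverse coherent sheaves. A perverse coherent sheaf supported on the small diagonal lies in a single cohomological degree, and this degree gives the sign. The argument is a coherent analogue of the use of smallness in [MR]. There is no decomposition theorem here, so we construct a filtration instead.

## 2. Perverse coherent sheaves

Let $S=\mathbb C^2$, with coordinate functions $x,y$ of torus weights $q,t$. Let $\Gamma=(GL_2\ltimes\mathbb C^2)\times H$, where $H$ is a product of general linear groups acting trivially on $S$. For a nonempty finite set $I$, we use bounded $\Gamma$-equivariant coherent complexes on $S^I$ and on its invariant open subsets. On other open subsets we use non-equivariant complexes.

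Put $F^\vee=R\mathcal Hom(F,\mathcal O)$. Call $F$ **perverse** if for all $i$

$$
\operatorname{codim}\operatorname{supp}\mathcal H^i(F)\ge2i,\qquad \operatorname{codim}\operatorname{supp}\mathcal H^i(F^\vee)\ge2i-1.
$$

Call $F$ **balanced** if both codimensions are at least $2i$; compare [Ka].

By the theorem of Deligne and Arinkin–Bezrukavnikov [AB, §3], the perverse objects form the heart of a t-structure. It is the one attached to the monotone and comonotone perversity $\lfloor\operatorname{codim}/2\rfloor$. Subobjects, images and filtrations below are taken in this abelian category. We use three standard properties.

**(P1)** Restriction to open sets and forgetting equivariance are exact.

**(P2)** Negative Ext groups between perverse objects vanish on every open set. Hence morphisms and subobjects glue along finite open covers, as in [BBD, §3.2]. For the same reason, equivariant morphisms are exactly the $\Gamma$-invariant non-equivariant morphisms.

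**(P3)** For an invariant open set $U$, every subobject $A\subset F|_U$ extends to a subobject of $F$. Indeed, restriction of bounded coherent derived categories is a Verdier quotient. So the inclusion is the restriction of some morphism $\tilde A\to F$, and we take the image of ${}^p\!H^0(\tilde A)\to F$.

**Lemma 1.**

(a) *Extensions, subobjects and external products of balanced objects are balanced.*

(b) *If $F,F'$ have finite filtrations with balanced quotients, then the product filtration on $F\boxtimes F'$ has associated graded $\operatorname{gr}F\boxtimes\operatorname{gr}F'$.*

(c) *If $m,m'$ are morphisms of balanced objects with balanced cokernels, then $\operatorname{im}(m\boxtimes m')=\operatorname{im}m\boxtimes\operatorname{im}m'$.*

*Proof.* Extensions are clear, and external products follow from the Künneth formula. If $A\subset F$ with $F$ balanced, then

$$
\operatorname{supp}\mathcal H^i(A^\vee)\subset\operatorname{supp}\mathcal H^i(F^\vee)\cup\operatorname{supp}\mathcal H^{i+1}((F/A)^\vee),
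$$

and the right side has codimension at least $2i$. This proves (a).

A distinguished triangle with all terms in the heart is a short exact sequence. Thus $\boxtimes$ preserves short exact sequences of balanced objects in each variable, which gives (b). For (c), factor each morphism through its image. By (a) and the hypothesis, all the kernels, images and cokernels are balanced, so $\boxtimes$ preserves the resulting epimorphisms and monomorphisms. ∎

For a set partition $\pi$ of $I$, let $\Delta_\pi\subset S^I$ be the locus where points in the same block coincide. Let $U_\pi$ be the locus where points in different blocks are distinct. Write $\Delta_I$ for the small diagonal. The sets $U_\pi$ with $|\pi|\ge2$ cover $S^I\setminus\Delta_I$. We have $U_\pi\cap U_{\pi'}=U_{\pi''}$, where $\pi''$ is the common refinement.

**Lemma 2.** *Let $n=|I|$, and consider equivariant objects on $S^I$.*

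(a) *A perverse object supported on $\Delta_I$ has the form $T[1-n]$ with $T$ a sheaf. It has a canonical finite filtration with quotients $L\otimes\mathcal O_{\Delta_I}[1-n]$, where each $L$ is a finite-dimensional representation of $GL_2\times H$.*

(b) *A perverse object that is balanced on $S^I\setminus\Delta_I$ is balanced.*

(c) *The object $L\otimes\mathcal O_{\Delta_\pi}[|\pi|-n]$ is balanced. If $|\pi|\ge2$, it has no nonzero morphisms to or from a perverse object supported on $\Delta_I$.*

*Proof.* (a) After dividing by translations, the cohomology sheaves of such an object $F$ are finite-length modules on $\mathbb C^{2n-2}$. So $\mathcal H^i(F^\vee)\neq0$ exactly when $\mathcal H^{2n-2-i}(F)\ne0$. The two perversity inequalities then force $F$ to lie in degree $n-1$. Now filter $T$ by the powers of the ideal of $\Delta_I$.

(b) A component of $\operatorname{supp}\mathcal H^i(F^\vee)$ contained in $\Delta_I$ equals $\Delta_I$, by translation invariance. Its codimension is even and at least $2i-1$, hence at least $2i$.

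(c) The subspace $\Delta_\pi$ has codimension $2(n-|\pi|)$. Both the object and its dual lie in degree $n-|\pi|$, so it is balanced. The two groups of morphisms are

$$
\operatorname{Ext}^{1-|\pi|}(L\otimes\mathcal O_{\Delta_\pi},T)\quad\text{and}\quad\operatorname{Ext}^{|\pi|-1}(T,L\otimes\mathcal O_{\Delta_\pi}).
$$

The first has negative degree. The second vanishes because $\mathcal O_{\Delta_\pi}$ has depth $2(|\pi|-1)>|\pi|-1$ along $\Delta_I$. ∎

## 3. Positivity for factorizable systems

Fix a homomorphism $\varepsilon:\mathbb N^r\to\mathbb Z/2$. From now on objects are graded by $\gamma\in\mathbb N^r$, and coherence and the other conditions are imposed degree by degree. Transposing tensor factors of degrees $\gamma,\gamma'$ carries the sign $(-1)^{\varepsilon(\gamma)\varepsilon(\gamma')}$, in addition to the usual cohomological sign.

A **factorizable system** consists of graded balanced objects $F_I$ on $S^I$, functorial in bijections of $I$, together with equivariant isomorphisms

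$$
\phi_\pi:\ \boxtimes_{J\in\pi}F_J\ \xrightarrow{\ \sim\ }\ F_I\quad\text{on }U_\pi .
$$

These must be compatible with bijections and transitive under refinement of $\pi$. We assume $F_{I,\gamma}=0$ for $|\gamma|<|I|$. Write $F_n=F_{\{1,\dots,n\}}$ and define

$$
\mathcal Z(F)=1+\sum_{n\ge1}\sum_{\gamma,i}(-1)^{i+\varepsilon(\gamma)}\,\zeta^\gamma\,\operatorname{ch}_{GL_2\times H}H^i(S^n,F_{n,\gamma})^{\mathfrak S_n}.
$$

**Proposition 3.** *For every factorizable system there are finite-dimensional representations $R_{n,\gamma}$ of $GL_2\times H$ such that*

$$
\mathcal Z(F)=\operatorname{Exp}\Big[\frac1{(1-q)(1-t)}\sum_{n,\gamma}(-1)^{n-1+\varepsilon(\gamma)}\,\zeta^\gamma\operatorname{ch}R_{n,\gamma}\Big].
$$

*Proof.* By induction on $n=|I|$ we construct:

* an increasing filtration $W$ of $F_I$, indexed by $\mathbb R$ and finite in each degree $\gamma$;
* an $(\mathbb N^r\times\mathbb R)$-graded representation $L_I$ of $GL_2\times H$, finite-dimensional in each degree $\gamma$;
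* a graded isomorphism

$$
\operatorname{gr}^WF_I\ \cong\ G_I:=\bigoplus_\pi\ \boxtimes_{J\in\pi}\big(L_J\otimes\mathcal O_{\Delta_J}[1-|J|]\big). \tag{4}
$$

On $U_\pi$ only the summands indexed by refinements of $\pi$ survive, so the $G_I$ have evident factorization isomorphisms. We require all the data to be functorial in bijections. We also require each $\phi_\pi$ to identify the product filtration with $W$, and to induce the evident factorization of $G_I$ under (4).

*Step 1: away from the diagonal.* Suppose the data are constructed for smaller sets. Let $G'$ be the sum of the terms in (4) with $|\pi|\ge2$, which is already defined. Put $U=S^I\setminus\Delta_I$; this is empty if $n=1$.

On each $U_\pi$ with $|\pi|\geq2$, transport the product filtration by $\phi_\pi$. By Lemmas 1(b) and 2(c), its associated graded is identified with $G'|_{U_\pi}$. By transitivity and the induction hypothesis, these filtrations and identifications agree on overlaps. By (P2) they glue. We obtain an $\mathfrak S_I$-invariant filtration of $F_I|_U$ and an $\mathfrak S_I$-equivariant isomorphism of its associated graded with $G'|_U$.

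*Step 2: across the diagonal.* Work in one degree $\gamma$, and let $w_1<\dots<w_m$ be the jumps of this filtration. Extend each step to $S^I$ by (P3). Replace each extension by the sum of all $\mathfrak S_I$-translates of it and of the earlier extensions. This gives an invariant chain

$$
0=A_0\subset A_1\subset\dots\subset A_m\subset F_I,
$$

with $F_I/A_m$ supported on $\Delta_I$.

Put $A=A_j/A_{j-1}$, and let $G$ be the part of $G'$ of weight $w_j$. We have an isomorphism $G|_U\cong A|_U$. In the same way, extend its graph to an $\mathfrak S_I$-invariant subobject $\Lambda\subset G\oplus A$.

The cokernel of $\Lambda\to G$ is a quotient of $G$ supported on $\Delta_I$. The kernel of $\Lambda\to A$ is a subobject of $G$ supported on $\Delta_I$. Both vanish by Lemma 2(c). With $\Lambda_0=\ker(\Lambda\to G)$, we therefore have

$$
\Lambda_0\subset\Lambda\subset A,\qquad\Lambda/\Lambda_0\cong G.
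$$

This isomorphism extends the given one on $U$, and $\Lambda_0$ and $A/\Lambda$ are supported on $\Delta_I$.

Thus $F_I$ has a finite invariant filtration whose quotients are $G'_{w_1},\dots,G'_{w_m}$, in this order, interspersed with objects supported on $\Delta_I$. By Lemma 2(a), refine the latter into pieces $L\otimes\mathcal O_{\Delta_I}[1-n]$. Give these pieces distinct real weights in the appropriate intervals between or beyond the $w_j$. Let $L_I$ be the sum of the representations $L$.

This establishes (4). Nothing has changed on $U$, so compatibility with the $\phi_\pi$ holds. We make the construction for one set of size $n$ and transport it by bijections. The induction is complete.

*Step 3: characters.* Euler characteristics are additive, so $\mathcal Z(F)=\mathcal Z(G)$. By (4), the space $\mathbb C\oplus\bigoplus_nH^*(S^n,G_n)^{\mathfrak S_n}$ is the symmetric algebra, with our sign rule, on

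$$
\bigoplus_nL_n^{\mathfrak S_n}\otimes\mathbb C[x,y]\,[1-n].
$$

Taking signed characters proves the proposition, with $R_{n,\gamma}=L_{n,\gamma}^{\mathfrak S_n}$. ∎

## 4. Proof of Theorem B

### 4.1. Hilbert schemes

Let $\operatorname{Hilb}^n$ be the Hilbert scheme of $n$ points on $S$. Its tautological bundle $B$ has character $B_\mu$ at the torus-fixed point $\mu$. Let $X_n=(\operatorname{Hilb}^n\times_{\operatorname{Sym}^nS}S^n)_{\rm red}$ be the isospectral Hilbert scheme. We use the following published results.

1. $X_n$ is Cohen–Macaulay of dimension $2n$, and $X_n/\mathfrak S_n=\operatorname{Hilb}^n$. Over $U_\pi$, disjoint union of subschemes identifies $X_n$ with the product of the isospectral schemes of the blocks [H1].
2. The direct image $P$ of $\mathcal O_{X_n}$ on $\operatorname{Hilb}^n$ is a vector bundle. Its fibre at $\mu$ has Frobenius character $\tilde H_\mu$ [H1].
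3. The punctual Hilbert scheme of length $m\geq1$ has dimension $m-1$ [Br].
4. For an equivariant vector bundle $\mathcal V$, we have $\chi(\operatorname{Hilb}^n,\mathcal V)=\sum_\mu\operatorname{ch}\mathcal V_\mu/D_\mu$ [H2, §3]. The same localization formula holds on products of Hilbert schemes.

For a map $\varrho:I\to\mathsf C$, form the product of the isospectral schemes of the sets $\varrho^{-1}(c)$. Let $\mathcal X_I$ be the disjoint union of these products over all $\varrho$. Let $p:\mathcal X_I\to S^I$ be the projection, which is proper. Over $U_\pi$ we have $\mathcal X_I=\prod_{J\in\pi}\mathcal X_J$.

**Lemma 4.** *For every equivariant vector bundle $\mathcal V$ on $\mathcal X_I$, the complex $Rp_*\mathcal V$ is balanced.*

*Proof.* Configurations with exactly $k$ distinct points form a locus of codimension $2(|I|-k)$. By fact 3, the fibres of $p$ over this locus have dimension at most $|I|-k$. So $R^ip_*$ of any coherent sheaf is supported in codimension at least $2i$.

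By Grothendieck duality and fact 1, $(Rp_*\mathcal V)^\vee=Rp_*(\mathcal V^*\otimes\omega_{\mathcal X_I})$ up to a character, where $\omega_{\mathcal X_I}$ is a sheaf. The same estimate therefore applies to the dual. ∎

### 4.2. The bundles attached to arrows

We use the monad description of the Ext bundle of Carlsson and Okounkov [CO]. For an arrow $\alpha$, let $B,B'$ be the tautological bundles on $\mathcal X_I$ belonging to $\alpha^-,\alpha^+$. On $K=\mathcal Hom(B,B')$ there are commuting operators $\mathsf x\varphi=x\varphi-\varphi x$ and $\mathsf y\varphi=y\varphi-\varphi y$. Consider the $\Gamma$-equivariant complex

$$
K\xrightarrow{d_0}(K\otimes S)\oplus B'\oplus(B^*\otimes\wedge^2S)\xrightarrow{d_1}K\otimes\wedge^2S,
$$

$$
d_0\varphi=(\mathsf x\varphi,\mathsf y\varphi,\varphi(1),0),\qquad d_1(a,b,\xi,\eta)=\mathsf xb-\mathsf ya+\eta\otimes1 .
$$

The map $d_0$ is injective on fibres, because $1$ generates $B$ over $\mathbb C[x,y]$. The map $d_1$ is surjective on fibres, because $K/(\mathsf xK+\mathsf yK)=B^*\otimes_{\mathbb C[x,y]}B'$ is spanned by $B^*\otimes1$.

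The middle cohomology is thus a vector bundle $E=E_\alpha$. Its character at the fixed point $(\mu,\nu)$ is $E_{\mu,\nu}$. Define $\beta:B'\to E$ by $\beta(\xi)=(0,0,\xi,0)$.

The bundle $E$ need not split over $U_\pi$ as the sum of the bundles $E_J$ of the blocks. It does split after choosing a linear projection, as in the factorization of [BFG]. For a nonzero linear form $\ell$ on $S$, let $U_\pi^\ell$ be the locus where $\ell$ separates points in different blocks. These sets cover $U_\pi$.

**Lemma 5.** *Over $U_\pi^\ell$ there are isomorphisms $\psi^\ell:\bigoplus_{J\in\pi}E_J\to E$. They are compatible with $\beta$, with bijections and with refinement, and $\Gamma$ permutes them. On $U_\pi^\ell\cap U_\pi^{\ell'}$ we have*

$$
\psi^{\ell'}=(1+\beta\delta)\psi^\ell\quad\text{for some }\delta:E\to B'\text{ with }\delta\beta=0.
$$

*Proof.* Over $U_\pi$ the bundles $B,B'$ split according to the blocks. Write $K=K_{\rm d}\oplus K_{\rm o}$ for the block-diagonal and off-diagonal parts. Choose coordinates with $\ell=x$. Then $\mathsf x$ is invertible on $K_{\rm o}$.

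Every class in $E$ therefore has a representative with $a_{\rm o}=0$, unique up to $d_0(K_{\rm d})$. For such a representative, the off-diagonal part of the equation $d_1=0$ says $b_{\rm o}=-\mathsf x^{-1}\theta$, where $\theta=(\eta\otimes1)_{\rm o}$. Hence

$$
\psi^x(a,b,\xi,\eta)=(a,\ b-\mathsf x^{-1}\theta,\ \xi,\ \eta)\qquad(a,b\in K_{\rm d})
$$

is an isomorphism. The condition $a_{\rm o}=0$ depends only on the line spanned by $\ell$, and the stated compatibilities follow from this description.

Two non-proportional forms may be taken to be $x$ and $y$. We have $\psi^y(a,b,\xi,\eta)=(a+\mathsf y^{-1}\theta,b,\xi,\eta)$. With $\varphi=\mathsf x^{-1}\mathsf y^{-1}\theta$, the difference $\psi^y-\psi^x$ is

$$
(\mathsf y^{-1}\theta,\mathsf x^{-1}\theta,0,0)=d_0\varphi-\beta(\varphi(1)).
$$

Put $\delta(a,b,\xi,\eta)=-\varphi(1)$. This depends only on $\eta$, so it is well defined on $E$ and satisfies $\delta\beta=0$. ∎

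### 4.3. The factorizable system

Take $H=(GL_N)^s$, and let $Y_i$ be the eigenvalues in the $i$-th factor. Let $\mathcal E=\bigoplus_\alpha E_\alpha$, where $E_\alpha$ is even if $\sigma_\alpha=1$ and odd otherwise. On a component of $\mathcal X_I$ with $n_c$ points over the vertex $c$, define the super vector bundle

$$
\mathcal V_I=\bigotimes_c(\det B_c)^{k_c}\otimes\bigotimes_i\big(P_{c_i}\otimes(\mathbb C^N)^{\otimes n_{c_i}}\big)^{\mathfrak S_{n_{c_i}}}\otimes\operatorname{Sym}\mathcal E .
$$

All factors are pulled back from $\prod_c\operatorname{Hilb}^{n_c}$. We give $(\det B_c)^{k_c}$ the parity $k_cn_c$. Grade $\mathcal V_I$ by $\gamma=(\mathbf n,\mathbf m)$, where $m_\alpha$ is the degree in $E_\alpha$. The parity in degree $\gamma$ is

$$
\varepsilon(\gamma)=\sum_ck_cn_c+\sum_{\sigma_\alpha=-1}m_\alpha .
$$

Put $F_I=Rp_*\mathcal V_I$. It is balanced by Lemma 4. Facts 1, 2 and 4 give

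$$
\mathcal Z(F)=\Omega,\qquad\text{with }\zeta^\gamma=v^{\mathbf n}u^{\mathbf m}. \tag{5}
$$

The first two groups of factors in $\mathcal V_I$ factorize canonically over $U_\pi$. For the determinants this follows from $B=\bigoplus B_J$, and the sign for permuting blocks is the one prescribed by the parity. For the second group it follows from fact 1: on subschemes with disjoint supports, $P_{n'+n''}=\operatorname{Ind}_{\mathfrak S_{n'}\times\mathfrak S_{n''}}^{\mathfrak S_{n'+n''}}(P_{n'}\boxtimes P_{n''})$.

Together with Lemma 5, this gives isomorphisms

$$
\phi_\pi^\ell:\boxtimes_{J\in\pi}F_J\to F_I\quad\text{on }U_\pi^\ell .
$$

We remove the dependence on $\ell$ by passing to an associated graded object. Let $\mathcal B=\bigoplus_\alpha B_{\alpha^+}$, with each summand graded like $E_\alpha$. The map $\beta:\mathcal B\to\mathcal E$ and multiplication in $\operatorname{Sym}\mathcal E$ give maps of vector bundles

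$$
m_j:\mathcal B^{\otimes j}\otimes\mathcal V_I\to\mathcal V_I .
$$

By Lemma 4, $Rp_*m_j$ is a morphism of balanced objects. Let $\Phi^jF_I$ be its image. This defines a decreasing filtration of $F_I$, finite in each degree.

**Lemma 6.** *The objects $\operatorname{gr}_\Phi F_I$ form a factorizable system.*

*Proof.* We first show by induction on $|I|$ that $\operatorname{gr}_\Phi F_I$ is balanced and that $\phi_\pi^\ell$ identifies the product filtration with $\Phi$.

Let $|\pi|\ge2$. Over $U_\pi^\ell$ we have $\mathcal B=\bigoplus_J\mathcal B_J$, compatibly with $\beta$. So $\Phi^jF_I$ is the sum of the images of the maps $\boxtimes_JRp_*m_{j_J}$ with $\sum j_J=j$. By induction and Lemma 1(c), these images are $\boxtimes_J\Phi^{j_J}F_J$. Lemma 1(b) now gives isomorphisms

$$
\operatorname{gr}\phi_\pi^\ell:\boxtimes_J\operatorname{gr}_\Phi F_J\to\operatorname{gr}_\Phi F_I\quad\text{on }U^\ell_\pi.
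$$

Thus $\operatorname{gr}_\Phi F_I$ is balanced away from $\Delta_I$. By Lemma 2(b) it is balanced everywhere. This also covers the case $|I|=1$.

Next we compare $\ell$ and $\ell'$. Let $\partial$ be the derivation of $\operatorname{Sym}\mathcal E$ extending the maps $\beta\delta$ of Lemma 5. Since $(\beta\delta)^2=0$, we have $\phi_\pi^{\ell'}=\exp(\partial)\,\phi_\pi^\ell$.

The map $\partial$ factors through $m_1$. Since $\delta\beta=0$, we also have $\partial\circ m_j=m_j\circ(1\otimes\partial)$, and this factors through $m_{j+1}$. Hence $\partial\Phi^j\subset\Phi^{j+1}$, and $\operatorname{gr}\phi_\pi^{\ell'}=\operatorname{gr}\phi_\pi^\ell$ on the overlap.

By (P2), these maps glue to an isomorphism on $U_\pi$. It is $\Gamma$-invariant because $\Gamma$ permutes the $\phi_\pi^\ell$, so it is equivariant. Transitivity and compatibility with bijections can be checked on the sets $U_\pi^\ell$, where they follow from Lemma 5. ∎

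By (5) and additivity, $\Omega=\mathcal Z(\operatorname{gr}_\Phi F)$. Apply Proposition 3, and decompose the $R_{n,\gamma}$ under $H$, with $N$ at least the length of every $\lambda^i$. The sign in $-(1-q)(1-t)\operatorname{Log}\Omega$ is $(-1)^{\sum n_c+\varepsilon(\gamma)}$, as claimed. This proves Theorem B. ∎

## 5. Proof of Theorem A

### Step 1: a rectangle

Triangulate a lattice rectangle by cutting every unit square along parallel diagonals. Let $e_0$ lie on the bottom side, and let $f$ be arbitrary. Every interior edge has $f_e=0$.

Label each horizontal edge $c$ by a partition $\nu_c$, so that the triangle below it sees $\nu_c$ and the triangle above it sees $\nu_c^{\mathsf T}$. In particular $\nu_{e_0}=\mu^{\mathsf T}$.

Each triangle has exactly one horizontal side. In a horizontal strip of height one, number the triangles consecutively, and let $\nu_i$ be the label on the horizontal side of the $i$-th triangle. Iqbal and Kashani-Poor [IK, §2.2] evaluate the sum over the partitions on the non-horizontal edges of the strip. For the appropriate direction of numbering, the result is the product of the following factors:

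* for each triangle, $s_\rho[1/z]$, where $\rho$ is the partition it sees on its horizontal side;
* for each pair $i<j$, the factor

$$
\operatorname{Exp}\big[(-1)^{j-i}Q_{ij}\,(z^{-1}+zB_{\nu_i})(z^{-1}+zB_{\nu_j}^*)\big].
$$

Here $t=q^{-1}$, and $Q_{ij}$ is the product of the $j-i$ variables $Q_e$ between the two triangles. We have used $\sum_kq^{\nu_k-k+1/2}=z^{-1}+zB_\nu$.

At $t=q^{-1}$ we have $(1-q)(1-t)=-z^2$ and $T_\nu=q^{\kappa_\nu/2}$, and

$$
(z^{-1}+zB_{\nu_i})(z^{-1}+zB_{\nu_j}^*)=z^{-2}+E_{\nu_j,\nu_i}.
$$

The hook formula gives

$$
s_\nu[1/z]\,s_{\nu^{\mathsf T}}[1/z]=\frac{(-1)^{|\nu|}}{D_\nu},\qquad s_\nu[1/z]=q^{\kappa_\nu/2}s_{\nu^{\mathsf T}}[1/z].
$$

Hence an interior horizontal edge $c$ contributes $Q_c^{|\nu_c|}/D_{\nu_c}$ to (1).

For the brane, put $Y=z\mathbf x$ plethystically. The standard specialization $\tilde H_\nu[Y;q,q^{-1}]=s_\nu[Y/(1-q)]/s_\nu[1/(1-q)]$ gives

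$$
s_\mu(\mathbf x)=s_\mu[1/z]\,\tilde H_{\mu^{\mathsf T}}[Y;q,q^{-1}].
$$

So, with $\nu=\mu^{\mathsf T}$, the edge $e_0$ contributes

$$
(-1)^{f|\mu|}q^{f\kappa_\mu/2}s_\mu[1/z]\,s_\mu(\mathbf x)=\frac{(-1)^{(f+1)|\nu|}\,T_\nu^{-(f+1)}\,\tilde H_\nu[Y;q,q^{-1}]}{D_\nu}.
$$

We conclude that

$$
Z=\operatorname{Exp}\Big[z^{-2}\sum_{\text{strips}}\sum_{i<j}(-1)^{j-i}Q_{ij}\Big]\cdot\Omega\big|_{t=q^{-1}}, \tag{6}
$$

where $\Omega$ is the series (3) for the following data.

* The vertices are the horizontal edges. Interior ones have $k_c=0$ and $v_c=Q_c$.
* The vertex $e_0$ has $k_{e_0}=-(f+1)$ and $v_{e_0}=1$, and carries the alphabet $Y$. The other horizontal boundary edges have $v_c=0$.
* Each pair $i<j$ in a strip gives an arrow from the horizontal side of triangle $j$ to that of triangle $i$, with $\sigma=(-1)^{j-i}$ and $u=Q_{ij}$.

These substitutions commute with $\operatorname{Log}$, and no denominator vanishes at $t=q^{-1}$. Only finitely many monomials $v^{\mathbf n}u^{\mathbf m}$ contribute to a given $Q^{\mathbf d}s_\lambda[Y]$, since $n_{e_0}=|\lambda|$.

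By Theorem B, each of them contributes $z^{-2}$ times an $SL_2$-character, with the sign $(-1)^{f|\lambda|+\sum d_e}=\epsilon(\mathbf d,\lambda)$. The first factor of (6) has the same form. This proves Theorem A for the rectangle, in every framing.

### Step 2: flips

Suppose an edge $e$ is the diagonal of a parallelogram formed by two triangles. Replace it by the other diagonal, and mark the new data with $+$. Write $Z=\operatorname{Exp}[-Q_e/z^2]\,Z^\circ$, and similarly for $Z^+$.

Fix the partitions $\rho_1,\dots,\rho_4$ on the sides of the parallelogram. Consider the sum over $\nu_e$ of the factors belonging to $e$ and its two triangles, divided by $\operatorname{Exp}[-Q_e/z^2]$. Konishi and Minabe [KM, Corollary 2.4 and Theorem 2.7] prove that this is a polynomial in $Q_e$. They also prove that, under $Q_e^+=Q_e^{-1}$, the flip multiplies it by

$$
(-Q_e)^{-\sum_i|\rho_i|}\,q^{(\kappa_{\rho_1}-\kappa_{\rho_2}+\kappa_{\rho_3}-\kappa_{\rho_4})/2}.
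$$

For those sides that are interior edges, the framing integers change by $-1,+1,-1,+1$ respectively [KM, §4]. This cancels the corresponding signs and powers of $q$. If $e_0$ is one of the sides, change $f$ by the same rule.

Then $(Z^+)^\circ=Z^\circ$ under the substitution

$$
Q_e^+=Q_e^{-1},\qquad Q_{e'}^+=Q_eQ_{e'}\ \text{ for each interior side }e',\qquad\mathbf x^+=Q_e\mathbf x\ \text{ if }e_0\text{ is a side}.
$$

Both sides are power series in the remaining variables whose coefficients are Laurent polynomials in $Q_e$. On this ring the substitution permutes monomials and commutes with $\operatorname{Log}$.

The substitution also preserves $\epsilon$. Indeed, $Q_e$ has sign $-1$, and exactly those variables that are multiplied by $Q_e$ have the parity of their framing changed. The omitted term $-Q_e/z^2$ has the required form. So Theorem A holds for all framings before the flip if and only if it holds for all framings after it.

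### Step 3: any polygon

By convexity, we can choose lattice coordinates in which $e_0$ is horizontal and the polygon lies above it. Enclose the polygon in a lattice rectangle whose bottom side contains $e_0$.

Extend the given triangulation to a unimodular triangulation of the rectangle, by adding non-crossing primitive segments for as long as possible. By Lawson's theorem, any two unimodular triangulations of a convex lattice polygon are connected by flips [DRS, Chapter 3]. So Steps 1 and 2 prove Theorem A for the extended triangulation.

Finally, set $Q_e=0$ for every edge that is not interior to the original polygon. This gives the original series (1) and preserves the asserted form of $\operatorname{Log}Z$. ∎

## 6. Proofs of the corollaries

**Corollary 1.** From $\sum_k\chi_kT^k=((1-T)^2-z^2T)^{-1}$ we get

$$
\chi_k=\sum_{g=0}^k\binom{k+g+1}{2g+1}z^{2g}.
$$

Write $\operatorname{ch}V_{\mathbf d,\lambda}=\sum_kb_k\chi_k$ with $b_k\in\mathbb Z_{\ge0}$. Then

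$$
\epsilon(\mathbf d,\lambda)N_{g,\mathbf d,\lambda}=\sum_kb_k\binom{k+g+1}{2g+1},
$$

and $b_G=|N_{G,\mathbf d,\lambda}|$. This gives the numerical assertions.

For the assertion about homology, let $\Theta=\sum ij\,\Theta_{(i,j)}$, where $\Theta_{(i,j)}$ is the toric divisor of the lattice point $(i,j)$. Modulo 2, a change of lattice coordinates alters the function $ij$ by an affine function. Affine functions give principal divisors, so the class of $\Theta$ modulo 2 is independent of coordinates.

For an interior edge $e$, choose coordinates in which $e$ joins $(0,0)$ to $(1,0)$ and the opposite vertices are $(0,1)$ and $(k,-1)$. Then $\Theta\cdot C_e=-k$, and one summand of the normal bundle has degree $\Theta_{(1,0)}\cdot C_e=-k$. Hence $f_e+1\equiv\Theta\cdot C_e\pmod 2$, as required. ∎

**Corollary 2.** The tangent character formula [Na, Chapter 5] is

$$
E_{\mu,\mu}=\sum_{\square\in\mu}(q^{-a-1}t^l+q^at^{-l-1}).
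$$

With $q=\mathsf z^2$ and $t=\mathsf w^2$, it gives

$$
\prod_\square(\mathsf z^{2a+1}-\mathsf w^{2l+1})^2=(-\mathsf{zw})^{|\mu|}\,T_\mu\operatorname{Exp}[-\mathsf{zw}E_{\mu,\mu}].
$$

The denominator of $\mathcal H_\mu$ equals $(-1)^{|\mu|}T_\mu D_\mu$. So the series defining $\mathbb H_{\boldsymbol\lambda}$ is (3) for one vertex with $g$ loops, with

$$
k=g-1,\qquad\sigma_\alpha=-1,\qquad v=(\mathsf{zw})^g,\qquad u_\alpha=\mathsf{zw}.
$$

We have $\langle s_\rho,h_\lambda\rangle\ge0$ for all $\rho,\lambda$. By Theorem B, $\mathbb H_{\boldsymbol\lambda}(\mathsf z,\mathsf w)$ is therefore a finite sum of terms

$$
(-\mathsf{zw})^{gn+|\mathbf m|}\operatorname{ch}R(\mathsf z^2,\mathsf w^2),
$$

where each $R$ is a representation of $GL_2$. Replacing $\mathsf z$ by $-\mathsf z$ makes every coefficient non-negative. ∎
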